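\documentclass[11pt]{article}

\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newcommand{\SC}{\mathrm{SC}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newenvironment{proof}
{\noindent {\bf Proof }}
{\hfill $\Box$\par\medskip}

\begin{document}

\title{Randomized Lower Bounds for Matroid Intersection\\ and Reachability by Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The matroid intersection problem asks for a largest common independent set of two matroids on $N$ elements, which can be accessed only through independence queries. Deterministic algorithms are known to need $\Omega(N\log N)$ queries, but no superlinear bound was known for randomized algorithms. We show that bounded-error algorithms also need $\Omega(N\log N)$ queries, even for two partition matroids. This comes from a tight bound in communication complexity. If Alice and Bob each hold a permutation of $n$ points, then deciding whether two given points lie on the same cycle of the product takes $\Theta(n\log n)$ bits, with constant error and any number of rounds. It follows that $s$-$t$ connectivity on $N$ vertices has randomized communication complexity $\Theta(N\log N)$, and that bipartite perfect matching needs $\Omega(N\log N)$ bits. The proof writes the function as a polynomial, evaluates its low-degree part at the average of a rectangle, and applies an amortized rank argument to the resulting transition matrix.
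\end{abstract}

\section{Introduction and Statement of Results}

In matroid intersection we are given two matroids on the same ground set of $N$ elements, and we want a largest set that is independent in both. Bipartite matching is the best known special case. An algorithm sees the matroids only through \emph{independence queries}: it names a set and one of the two matroids, and is told whether the set is independent. How many queries are needed? The question goes back to Welsh~\cite{welsh}. Polynomially many suffice by the work of Edmonds~\cite{edmonds}, and for matroids of rank $r$ a randomized algorithm can do with $\tilde O(Nr^{3/4})$~\cite{blikstad}.

The lower bounds are much weaker. Harvey~\cite{harvey} proved $(\log 3)N-o(N)$, and Blikstad, Mukhopadhyay, Nanongkai and Tu~\cite{bmnt} raised this to $\Omega(N\log N)$. Both bounds come from communication complexity, and both are for deterministic algorithms. Whether \emph{randomized} algorithms need a superlinear number of queries has remained open; see Aprile and Ronco~\cite{aprile} for a recent statement of the problem. In this paper we show that they do.

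\subsection{Lower bounds for communication}

Let $U$ and $W$ be disjoint sets of size $n$, and fix distinct $s,t\in U$. Alice receives a bijection $\sigma:U\to W$ and Bob receives a bijection $\tau:W\to U$. The \emph{same-cycle} function, studied in~\cite{harvey}, has $\SC_n(\sigma,\tau)=1$ iff $s$ and $t$ lie on the same cycle of $\pi=\tau\circ\sigma$. Let $R(f)$ denote public-coin communication complexity with error $1/3$ and no limit on the number of rounds. Our main result is
\begin{equation}\label{eqmain}
R(\SC_n)\in\Theta(n\log n).
\end{equation}
So up to a constant factor, nothing beats having Alice send her whole input.

This is a special case of several problems on an $N$-vertex graph whose edges are divided between the players. Hajnal, Maass and Tur\'an~\cite{hmt} showed in 1988 that $s$-$t$ connectivity and bipartiteness have deterministic complexity $\Theta(N\log N)$. For randomized protocols, reductions from disjointness give only $\Omega(N)$~\cite{bfs,ks,razborov}. Equation~(\ref{eqmain}) closes this gap. It also gives a randomized $\Omega(N\log N)$ bound for bipartite perfect matching, which was asked for in~\cite{bbemn}.

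The closest earlier work is on connectivity of the whole graph. Raz and Spieker~\cite{razspieker} proved a nondeterministic $\Omega(N\log\log N)$ bound, and Zhang~\cite{zhang} recently improved it to $\Omega(N\log N)$. Randomized $\Omega(N\log N)$ bounds were shown for one round~\cite{sunwoodruff} and for two rounds~\cite{rrv}. Zhang also proved $\Omega((N/r)\log N)$ for $r$ rounds, and $\Omega(N\log\min(1/\eps,N))$ for error $\eps$. None of these bounds is superlinear when the error is constant and the rounds are unlimited.

\subsection{Lower bounds for queries}

The same-cycle function can be phrased as the intersection of two partition matroids, one known to Alice and one to Bob. An independence query then costs one bit of communication. Hence bounded-error algorithms for matroid intersection need $\Omega(N\log N)$ queries, even to decide whether there is a common base.

We prove~(\ref{eqmain}) as a bound on the information that a protocol reveals about uniformly random inputs. Such bounds add up over independent instances. We use this to show that finding a $(1-\eps)$-approximate solution takes $\Omega(N\log(1/\eps))$ queries.

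\subsection{The technique}

Our proof has parallels with the work of Buhrman and de Wolf~\cite{bw}. They write a communication problem as a polynomial in which every monomial splits into a part for Alice and a part for Bob, and they bound communication by the logarithm of a rank. They deal with prior entanglement by reusing it over many runs, so that its one-time cost vanishes in the average. They deal with approximation by killing the monomials of high degree with a random blocking set. Their theorems cannot give~(\ref{eqmain}) as they stand, because the communication matrix of $\SC_n$ has rank only $2^{O(n)}$ (Proposition~\ref{proprank}). We work with a different matrix.

The function $\SC_n$ is a sum of split monomials, one for each path from $s$ to $t$. Condition on the transcript of a $c$-bit protocol, and let $M$ be the average of the permutation matrix of $\pi$. We reuse the same inputs for many short walks, revealing edges as we go, and spread two one-time costs over this process. The first is the communication. Once a small fraction of the edges has been revealed and contracted, $M$ has only $2^{O(c/n)}$ singular values above $1/2$. This is a log-rank bound per vertex. The second is the dependence among the edges of one player. For most of the walks, monomials of low degree can be evaluated as if these edges were independent, that is, by taking powers of $M$. A random cutoff, which acts like a blocking set, removes the monomials of high degree.

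The main new step is a count of short cycles. When $M$ has few large singular values, each of its nearly invariant directions accounts for about $\ln L$ cycles of length up to roughly $L$. A random permutation has only about $\ln L$ such cycles, and the constant vector already accounts for them. So for most transcripts there is no second direction, and $M$ mixes. The walk from $s$ then runs into $t$ with probability $\Omega(1/n)$ per step, even if the protocol has announced that it never will.

Some ingredients are borrowed. Fixing edges that have become too likely is a form of the density restoration used in lifting theorems~\cite{gpw}. Weakening dependence by revealing coordinates is known as pinning or correlation rounding~\cite{montanari,raghavendratan}. The series by which we count cycles is the loop measure of a Markov chain~\cite{lejan}. The idea of forcing extra cycles inside a large rectangle goes back to~\cite{razspieker}.

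In summary, we prove the following for bounded-error randomized computation.
\begin{itemize}
\item Matroid intersection needs $\Omega(N\log N)$ independence queries, and finding a $(1-\eps)$-approximation needs $\Omega(N\log(1/\eps))$.
\item Undirected and directed $s$-$t$ connectivity and bipartiteness have communication complexity $\Theta(N\log N)$. Bipartite perfect matching needs $\Omega(N\log N)$ bits.
\item Following $k$ pointers needs $\Omega(k\log k)$ bits, however many rounds are used.
\end{itemize}

\section{Preliminaries}

We write $\log$ for the binary logarithm. Entropy $\Ent$ and mutual information $\Inf$ are measured with natural logarithms. For a real matrix $A$, we use $\|A\|$ for the operator norm, $\|A\|_F$ for the Frobenius norm, and $\|A\|_1$ for the sum of the absolute values of the entries. A doubly stochastic matrix has $\|A\|\le1$. We use Pinsker's inequality in the following form: if $p$ is the distribution of $Y$ and $p_O$ is its distribution given $O$, then $\E\|p_O-p\|_1^2\le 2\,\Inf(Y;O)$.

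A \emph{rectangle} is an event of the form ``$\sigma\in A$ and $\tau\in B$''. Independent inputs stay independent when we condition on a rectangle. Every transcript of a deterministic protocol defines a rectangle, and we assume that the transcript determines the output. See~\cite{kn} for background.

If $\sigma$ and $\tau$ are independent and uniform, then $\pi$ is a uniform permutation of $U$. We need three standard facts about it. The cycle through a given point has length uniform in $\{1,\ldots,n\}$. The expected number of cycles of length $\ell\le n$ is $1/\ell$. Two given points lie on the same cycle with probability $1/2$.

A \emph{partition matroid} is specified by disjoint subsets of the ground set, called blocks. Elements outside all blocks are \emph{loops}. A set is independent if it contains no loop and at most one element of each block.

The next proposition shows that neither the rank of the communication matrix nor the size of monochromatic rectangles can give a superlinear bound for $\SC_n$. The rank was analyzed in~\cite{harvey}. We give a short proof in Appendix~\ref{apprank}; nothing else depends on it.

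\begin{proposition}\label{proprank}
The communication matrix of $\SC_n$ has real rank at most $9^n+1$. Its ones and its zeroes can each be covered by $4^n$ monochromatic rectangles.
\end{proposition}

\section{Polynomials on Rectangles}\label{secpoly}

\subsection{Walks and monomials}

In this section $|U|=|W|=m$. We describe the inputs by 0/1-variables, with $x_{uw}=1$ iff $\sigma(u)=w$, and $y_{wu}=1$ iff $\tau(w)=u$. A \emph{walk of length $\ell$ from $a$ to $b$} is a sequence $\gamma=(u_0,w_1,u_1,\ldots,w_\ell,u_\ell)$ with $u_i\in U$, $w_i\in W$, $u_0=a$ and $u_\ell=b$. Repetitions are allowed. For a set $\Gamma$ of walks define
$$
p_\Gamma(x,y)=\sum_{\gamma\in\Gamma}\Big(\prod_{i}x_{u_{i-1}w_i}\Big)\Big(\prod_{i}y_{w_iu_i}\Big).
$$
The monomial of $\gamma$ is 1 exactly when $\gamma$ is the walk obtained from $a$ by applying $\sigma$ and $\tau$ in turn. For example, the same-cycle function is $p_\Gamma$ for the set $\Gamma$ of repetition-free walks from $s$ to $t$.

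Now let $\sigma$ and $\tau$ be independent random bijections, not necessarily uniform. Their averages $P=\E x$ and $Q=\E y$ are doubly stochastic matrices. We call the pair \emph{$K$-spread} if all entries of $P$ and $Q$ are at most $K/m$. In that case the \emph{transition matrix} $M=PQ$ and all its positive powers also have entries at most $K/m$. The \emph{weight} of a walk is the value of its monomial at $(P,Q)$. The walks of length $\ell$ from $a$ to $b$ have total weight $M^\ell(a,b)$.

\subsection{Evaluating at the average}

We would like to replace $\E\,p_\Gamma(x,y)$ by $p_\Gamma(P,Q)$. The error depends on how much the averages move when a walk is revealed. For $a,b\in U$ (possibly equal) and $d\ge0$, the \emph{probe} $(a,b,d)$ reveals
\begin{enumerate}
\item the vertex $w_*=\tau^{-1}(b)$ and its predecessor $\sigma^{-1}(w_*)$, and
\item the vertices $w_i=\sigma(u_{i-1})$ and $u_i=\tau(w_i)$ for $i=1,\ldots,d$, where $u_0=a$.
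\end{enumerate}
Let $P'$ and $Q'$ be the averages of $x$ and $y$ conditioned on the outcome. The \emph{disturbance} of the probe is
$$
\eta(a,b,d)=\frac1m\,\E\big[\|P'-P\|_1+\|Q'-Q\|_1\big].
$$
We will be estimating probabilities of order $1/m$, so the factor $1/m$ in the next lemma is essential.

\begin{lemma}\label{lemeval}
Let $(\sigma,\tau)$ be $K$-spread, $\ell\ge2$, and $\Gamma$ a set of walks of length $\ell$ from $a$ to $b$. Then
$$
\E\,p_\Gamma(x,y)\ \ge\ p_\Gamma(P,Q)-\frac{2\ell K^3}{m}\,\eta(a,b,\ell).
$$
\end{lemma}

\begin{proof}
Write $\eta=\eta(a,b,\ell)$ and $r=2\ell-2$. Let $T$ be the stochastic matrix on $U\cup W$ that equals $P$ on $U\times W$ and $Q$ on $W\times U$. Consider the random sequence
$$
V_0=\tau^{-1}(b),\quad V_1=\sigma(a),\quad V_2=\tau(V_1),\quad V_3=\sigma(V_2),\quad\ldots,\quad V_r=\tau(V_{r-1}).
$$
For $h=(v_0,\ldots,v_i)$ let $\mu(h)=\Pr[(V_0,\ldots,V_i)=h]$. For $i\ge1$ we compare $\mu$ with the probability distribution
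$$
\nu(h)=Q(v_0,b)\,P(a,v_1)\,T(v_1,v_2)\cdots T(v_{i-1},v_i).
$$
The two agree for $i=1$, because $\sigma$ and $\tau$ are independent. If $\mu(h)>0$, let $T_h$ and $P_h$ be the versions of $T$ and $P$ conditioned on $h$. The outcome of the probe determines $h$, so by convexity
\begin{equation}\label{eqconvex}
\sum_h\mu(h)\,\|T_h-T\|_1\le m\eta\qquad\mbox{for each fixed }i\le r.
\end{equation}

{\bf Step 1: $\mu$ is close to $\nu$.}
Let $i\ge1$, and let $h^-$ be $h$ without its last entry $v_i$. The event $h^-$ is a rectangle. Passing from $h^-$ to $h$ puts a further condition on one player's input, while $V_{i+1}$ is the image of $v_i$ under the \emph{other} player's input. Hence, given $h$, the distribution of $V_{i+1}$ is the row $T_{h^-}(v_i,\cdot)$.

Define $\lambda(h)=\mu(h)$ for $i=1$, and extend it by
$$
\lambda(h,v)=\lambda(h)\cdot\min\{T(v_i,v),\,T_{h^-}(v_i,v)\},
$$
which we take to be 0 if $\lambda(h)=0$. By induction $\lambda\le\mu$ and $\lambda\le\nu$. Also $\lambda(h)\le\mu(h^-)K/m$. So by~(\ref{eqconvex}), the mass that $\lambda$ loses in going from $i$ to $i+1$ is
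$$
\sum_h\lambda(h)\cdot\frac12\|T_{h^-}(v_i,\cdot)-T(v_i,\cdot)\|_1
\ \le\ \frac{K}{2m}\sum_{h^-}\mu(h^-)\,\|T_{h^-}-T\|_1\ \le\ \frac{K\eta}{2}.
$$
At $i=r$ the total mass of $\lambda$ is therefore $1-\eps$, with $\eps\le(\ell-1)K\eta$. In particular, $\mu$ and $\nu$ are within total variation distance $\eps$.

{\bf Step 2: the closing edge.}
Write a full sequence as $h=(v_0,g,v_r)$, where $g=(v_1,\ldots,v_{r-1})$. Such sequences correspond one-to-one to the walks $(a,v_1,\ldots,v_r,v_0,b)$ of length $\ell$. The walk has weight $\nu(h)P(v_r,v_0)$, and its monomial has expectation $\mu(h)P_h(v_r,v_0)$. The conditions that $h$ puts on $\sigma$ involve only $g$, so we may write $P_h=P_g$. Since $\lambda\le\mu$ and $\lambda\le\nu$,
$$
p_\Gamma(P,Q)-\E\,p_\Gamma(x,y)\ \le\ \sum_h(\nu(h)-\lambda(h))\,P(v_r,v_0)
+\sum_h\lambda(h)\,\big(P(v_r,v_0)-P_g(v_r,v_0)\big)_+ .
$$
The first sum is at most $\eps K/m$. In the second we use $\lambda(h)\le\nu(h)\le(K/m)^2\nu(g)$, where $\nu(g)$ is the marginal probability of $g$. Summing over $v_0$ and $v_r$ gives the bound
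$$
\frac{K^2}{m^2}\sum_{g:\,\mu(g)>0}\nu(g)\cdot\frac12\|P-P_g\|_1
\ \le\ \frac{K^2}{m^2}\Big(\frac{m\eta}{2}+m\eps\Big).
$$
Here we replaced $\nu$ by $\mu$, using Step~1 and $\frac12\|P-P_g\|_1\le m$, and then applied~(\ref{eqconvex}). The two bounds add up to at most $2\ell K^3\eta/m$.
\end{proof}

\section{Low Rank Forces Short Cycles}\label{secrank}

In this section $M$ is any $m\times m$ doubly stochastic matrix with entries at most $K/m$. Then $\|M\|_F^2\le K$, so $M$ is within operator distance $1/2$ of a matrix of rank at most $4K$. Because of this, the contribution of a nearly invariant vector to the traces of the powers of $M$ cannot be cancelled. The precise statement is proved in Appendix~\ref{apptrace}:

\begin{lemma}\label{lemtrace}
Let $k\in\{1,2\}$, and let $f_1,\ldots,f_k$ be orthonormal real vectors with $\|(I-M)f_i\|\le\eps$. Then for $0<\theta<1$,
$$
\sum_{\ell\ge2}(1-\theta)^\ell\tr(M^\ell)\ \ge\ k\Big(\frac1\theta-\frac{\eps}{\theta^2}\Big)-22K.
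$$
\end{lemma}

Let $L\ge4K^2$ and $z=1-1/L$. Define
$$
\Phi(M)=\sum_{\ell\ge2}\frac{z^\ell}{\ell}\tr(M^\ell).
$$
We call $M$ \emph{mixing} if $\sum_{\ell\ge2}z^\ell M^\ell(a,b)\ge L/(4m)$ for all $a,b$. If $L$ is a large power of $K$, then failure to mix nearly doubles our lower bound on $\Phi$:

\begin{lemma}\label{lemdouble}
$\Phi(M)\ge\ln(L/K)-23$. If $M$ is not mixing, then $\Phi(M)\ge2\ln(L/K^2)-27$.
\end{lemma}

\begin{proof}
Suppose we have $k$ vectors as in Lemma~\ref{lemtrace}, with $1/L\le\eps\le1/K$. All the traces are nonnegative, so
$$
\Phi(M)=\int_{1/L}^1\sum_{\ell\ge2}(1-\theta)^{\ell-1}\tr(M^\ell)\,d\theta
\ \ge\ \int_\eps^{1/K}\Big(\frac k\theta-\frac{k\eps}{\theta^2}-22K\Big)d\theta
\ \ge\ k\ln\frac1{K\eps}-k-22.
$$
The normalized all-one vector, with $k=1$ and $\eps=1/L$, gives the first bound.

Suppose mixing fails at $(a,b)$. Let $G=(I-zM)^{-1}$, let $p$ be row $a$ of $M$, and let $q$ be column $b$. The sum in the definition of mixing is $z^2\langle p,Gq\rangle$. Since $z^2\ge1/2$, we get $\langle p,Gq\rangle<L/(2m)$. Let $p_0$ and $q_0$ be the components of $p$ and $q$ orthogonal to the all-one vector. Both have norm at most $\sqrt{K/m}$. The matrix $G$ multiplies the all-one vector by $L$ and preserves its orthogonal complement, so $\langle p,Gq\rangle=L/m+\langle p_0,Gq_0\rangle$. It follows that $\|Gq_0\|>L/(2\sqrt{Km})$.

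The unit vector $f=Gq_0/\|Gq_0\|$ is orthogonal to the all-one vector and has $\|(I-zM)f\|\le2K/L$. Hence $\|(I-M)f\|\le3K/L$. Taking $k=2$ and $\eps=3K/L$ gives the second bound.
\end{proof}

\section{The Lower Bound for Same-Cycle}\label{secmain}

We now show that a protocol for $\SC_n$ has to reveal a constant fraction of the entropy of its inputs.

\begin{theorem}\label{thinfo}
Let $n$ be sufficiently large, and let $\sigma$ and $\tau$ be independent and uniform. Let $\Pi$ be a random variable with finitely many values, such that $\sigma$ and $\tau$ are independent given $\Pi$. Suppose some function $\out(\Pi)$ equals $\SC_n(\sigma,\tau)$ with probability at least $1-10^{-5}$. Then
$$
\Inf(\sigma,\tau;\Pi)\ge10^{-6}\,n\ln n.
$$
\end{theorem}

\begin{theorem}\label{thsc}
$R(\SC_n)\in\Theta(n\log n)$.
\end{theorem}

\begin{proof}
For the upper bound Alice sends $\sigma$. For the lower bound, reduce the error to $10^{-5}$ by a constant number of repetitions. Then fix the coins so that the error on uniform inputs is at most $10^{-5}$. Theorem~\ref{thinfo} applies to the transcript, whose entropy is $O(R(\SC_n))$.
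\end{proof}

The rest of this section proves Theorem~\ref{thinfo}. We assume that $\Inf(\sigma,\tau;\Pi)<10^{-6}n\ln n$ and show that the error exceeds $10^{-5}$. The parameters are
$$
K=\lfloor n^{1/100}\rfloor,\qquad L=K^{30},\qquad z=1-\frac1L,\qquad J=\Big\lfloor\frac{n}{1000L}\Big\rfloor.
$$

\subsection{Opening vertices}

Consider an observer who is told $\Pi$ and then asks questions about the inputs. To \emph{open} a vertex $w\in W$ is to learn both $\sigma^{-1}(w)$ and $\tau(w)$, and hence one arc $u\to\pi(u)$. The known arcs divide $U$ into closed cycles and directed paths. We call the paths \emph{chains}; a single vertex counts as a chain. The \emph{size} $|a|$ of a chain $a$ is its number of vertices.

If $m$ vertices of $W$ are unopened, then there are exactly $m$ chains. They form a \emph{reduced instance}. In it, Alice maps a chain to the image under $\sigma$ of its last vertex, and Bob maps an unopened $w$ to the chain that starts at $\tau(w)$. A cycle of the reduced instance corresponds to a cycle of $\pi$, whose length is the sum of the sizes of its chains.

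Every question will be about $\sigma$ alone or about $\tau$ alone. So the two inputs stay independent, given all that the observer knows. From now on $m$, $P$, $Q$, $M$ and $\eta$ refer to the current reduced instance under this conditional distribution. The observer has coins of his own, and performs the following two steps in each of $J$ rounds (doing nothing once $m=0$).
\begin{enumerate}
\item {\bf Test.} While some entry of $P$ or $Q$ exceeds $K/m$, take the first such entry and ask whether that edge is present. If it is, open its endpoint in $W$ by asking for the other edge there.
\item {\bf Probe.} Choose $d\ge0$ with $\Pr[d=\ell]=z^\ell/L$, and toss a fair coin. If the coin shows heads, and $s$ and $t$ lie on two different chains, let $a$ and $b$ be these chains, respectively. Otherwise let $a=b$ be a uniformly random chain. Carry out the probe $(a,b,d)$, which opens $w_*,w_1,\ldots,w_d$.
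\end{enumerate}
No edge is tested twice, so the first step ends, and it ends with a $K$-spread instance. In the second step $\Pr[d\ge\ell]=z^\ell$, $\E[d+1]=L$ and $\E[d^2]\le2L^2$. Note that $z^\ell$ is the probability that the monomial of a path of length $\ell$ survives a random blocking set of density $1/L$ in $W$.

The \emph{state} $\omega_j$ is all that the observer knows between the two steps of round $j$. A state is \emph{small} if at most $n/20$ vertices are open, and \emph{live} if $s$ and $t$ lie on two different chains. For a small state, let $\xi$ be the expectation of $\eta(a,b,d)^2$ over the choice of $(a,b,d)$. A state is \emph{stable} if it is small and $\sqrt\xi\le1/(64K^3L)$. It is \emph{mixing} if its matrix $M$ is.

Below, $j$ is uniform in $\{1,\ldots,J\}$ and independent of everything else.

\subsection{Amortization}

We first charge the successful tests to the information in $\Pi$, at a price of about $\ln K$ each.

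\begin{lemma}\label{lemopen}
The expected number of vertices opened in all $J$ rounds is at most $n/500$.
\end{lemma}

\begin{proof}
Let $D$ be $2\ln(m!)$ minus the entropy of the current conditional distribution of $(\sigma,\tau)$. The reduced instance determines the inputs, so $D\ge0$ at all times. Initially $\E D=\Inf(\sigma,\tau;\Pi)$.

A probe opens its new vertices one at a time. Each takes two questions with at most $m$ possible answers each, so the entropy falls by at most $2\ln m$ in expectation. Meanwhile $2\ln(m!)$ falls by exactly $2\ln m$. Thus probes do not increase $\E D$.

Now consider a test that succeeds with probability $p>K/m$. Its answer has entropy at most $p\ln(e/p)$. With probability $p$, one more question is asked and $m$ falls by 1. The expected change in $D$ is therefore at most
$$
p\ln(e/p)+p\ln m-2p\ln m=-p\,(\ln(pm)-1)\le-p\,(\ln K-1).
$$
There are at most $2n^2$ tests. Summing over them, the expected number of successful tests is at most $\Inf(\sigma,\tau;\Pi)/(\ln K-1)\le n/1000$. The probes open at most $JL\le n/1000$ vertices in expectation.
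\end{proof}

A single probe may move the averages a great deal, but all the probes draw on the same bounded supply of entropy:

\begin{lemma}\label{lemstable}
$\Pr[\omega_j\mbox{ is stable}]\ge0.95$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemopen} and Markov's inequality, $\omega_j$ is small with probability at least $0.96$.

Let $\Psi$ be the sum of the entropies of the $2n$ values $\sigma(u)$ and $\tau(w)$, each under the current conditional distribution. Then $0\le\Psi\le2n\ln n$, and no question increases $\Psi$ in expectation. Fix a small state and a choice $(a,b,d)$, and let $\Delta$ be the expected fall in $\Psi$ during the probe. This is the sum, over the $2m$ rows of $P$ and $Q$, of the mutual information between the value described by that row and the outcome of the probe. By Cauchy-Schwarz and Pinsker's inequality,
$$
\eta(a,b,d)^2\le\frac{1}{m^2}\cdot2m\cdot2\Delta\le\frac{8\Delta}{n}.
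$$
Put $\xi=0$ for states that are not small. Summing over the rounds gives $J\cdot\E[\xi(\omega_j)]\le16\ln n$. Hence $\omega_j$ is small but not stable with probability at most
$$
\frac{16\ln n}{J}\,(64K^3L)^2\in O\Big(\frac{K^{96}\ln n}{n}\Big),
$$
which tends to 0.
\end{proof}

\subsection{Counting cycles}

Let $Z$ be the number of cycles of $\pi$ of length at most $KL$.

\begin{lemma}\label{lemcount}
If $\omega$ is a stable state with transition matrix $M$, then $\E[Z\mid\omega]\ge\Phi(M)-4$.
\end{lemma}

\begin{proof}
Let $\Gamma(a,\ell)$ be the set of walks of length $\ell$ from $a$ to $a$ in the reduced instance such that
\begin{enumerate}
\item $u_i\ne a$ for $0<i<\ell$, and
\item $|u_0|+\cdots+|u_{\ell-1}|\le KL$.
\end{enumerate}
Then $p_{\Gamma(a,\ell)}(x,y)$ is the indicator that $a$ lies on a cycle of exactly $\ell$ chains, of total size at most $KL$. Therefore
\begin{equation}\label{eqZ}
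Z\ge\sum_{\ell\ge2}\frac{z^\ell}{\ell}\sum_a p_{\Gamma(a,\ell)}(x,y).
\end{equation}
Summed over all $a$, the closed walks of length $\ell$ have weight $\tr(M^\ell)$. Those that violate the first condition have weight at most
$$
\sum_a\sum_{0<i<\ell}M^i(a,a)M^{\ell-i}(a,a)\le\frac{\ell K^2}{m}.
$$
By Markov's inequality and cyclic symmetry, those that violate the second have weight at most
$$
\frac{\ell}{KL}\sum_a|a|\,M^\ell(a,a)\le\frac{\ell}{KL}\cdot\frac{nK}{m}\le\frac{2\ell}{L}.
$$
Take expectations in~(\ref{eqZ}) and apply Lemma~\ref{lemeval}:
$$
\E[Z\mid\omega]\ \ge\ \Phi(M)-\frac{LK^2}{m}-2-2K^3\sum_{\ell\ge2}z^\ell\cdot\frac1m\sum_a\eta(a,a,\ell).
$$
We have $LK^2/m\le1$. The observer probes from a uniformly random chain with probability at least $1/2$, so by Cauchy-Schwarz the last term is at most $2K^3L\sqrt{2\xi}\le1$.
\end{proof}

A uniform permutation does not have enough cycles for the second case of Lemma~\ref{lemdouble} to occur often:

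\begin{lemma}\label{lemmixing}
$\Pr[\omega_j\mbox{ is stable and mixing}]\ge0.82$.
\end{lemma}

\begin{proof}
We have $\E Z\le1+\ln(KL)=1+31\ln K$. By Lemmas~\ref{lemdouble} and~\ref{lemcount}, $\E[Z\mid\omega]\ge29\ln K-27$ for every stable state, and $\E[Z\mid\omega]\ge56\ln K-31$ for every stable state that is not mixing. For all other states we use $Z\ge0$. Let $q$ be the probability that $\omega_j$ is stable but not mixing. Averaging over the states, dividing by $\ln K$ and using Lemma~\ref{lemstable}, we obtain
$$
29\cdot0.95+27q\le31+o(1).
$$
Hence $q\le0.13$ for large $n$.
\end{proof}

\subsection{Joining $s$ to $t$}

Say that $s$ and $t$ are \emph{joined} if the known arcs put them on the same chain or the same closed cycle. This implies $\SC_n(\sigma,\tau)=1$.

\begin{lemma}\label{lemjoin}
Given a state that is stable, mixing and live, the next probe joins $s$ and $t$ with probability at least $L/(16n)$.
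\end{lemma}

\begin{proof}
Suppose the coin shows heads, so that $a$ and $b$ are the chains of $s$ and $t$. Let $\Gamma(\ell)$ be the set of walks of length $\ell$ from $a$ to $b$ with $u_i\ne b$ for $0<i<\ell$. The other walks of length $\ell$ from $a$ to $b$ have weight at most $\sum_{0<i<\ell}M^i(a,b)M^{\ell-i}(b,b)\le\ell K^2/m^2$.

The events $p_{\Gamma(\ell)}(x,y)=1$ are disjoint for different $\ell$. If one of them occurs and $d\ge\ell$, then $s$ and $t$ become joined. By Lemma~\ref{lemeval} and mixing, this has probability at least
$$
\sum_{\ell\ge2}z^\ell\,\E\,p_{\Gamma(\ell)}(x,y)\ \ge\ \frac{L}{4m}-\frac{L^2K^2}{m^2}-\frac{2K^3L}{m}\,\E_d[d\cdot\eta(a,b,d)].
$$
The second term is at most $L/(16m)$ for large $n$. By Cauchy-Schwarz, $\E_d[d\cdot\eta(a,b,d)]\le\sqrt{2L^2}\sqrt{2\xi}$, so by stability the third term is also at most $L/(16m)$. This leaves $L/(8m)\ge L/(8n)$, and heads has probability $1/2$.
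\end{proof}

We can now finish the argument.

\medskip

\begin{proof}{\bf of Theorem~\ref{thinfo}.}
With probability at least $1/2-10^{-5}$ we have $\SC_n(\sigma,\tau)=\out(\Pi)=0$. With probability at least $0.9$, both $s$ and $t$ lie on cycles of length greater than $n/20$. If both of these events occur, then every small state is live. Together with Lemma~\ref{lemmixing} this gives
$$
\Pr[\out(\Pi)=0\mbox{ and }\omega_j\mbox{ is stable, mixing and live}]\ \ge\ \frac12-10^{-5}-0.1-0.18\ \ge\ 0.2.
$$
This event is determined by $\omega_j$, so Lemma~\ref{lemjoin} applies conditionally on it. At most one probe in the whole process can start from a live state and join $s$ and $t$. Adding up over the $J$ rounds,
$$
\Pr[\out(\Pi)=0\mbox{ and }\SC_n(\sigma,\tau)=1]\ \ge\ J\cdot0.2\cdot\frac{L}{16n}=\frac{1-o(1)}{80000}>10^{-5},
$$
a contradiction.
\end{proof}

\section{Applications}

The basic reductions in this section are standard; compare~\cite{harvey,bmnt,bbemn}.

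\subsection{Matroid intersection}

\begin{theorem}\label{thmatroid}
A randomized algorithm that decides, with error at most $1/3$, whether two matroids on $N$ elements have a common base needs $\Omega(N\log N)$ independence queries. This holds even for partition matroids with blocks of size at most 2.
\end{theorem}

\begin{proof}
Take the ground set $W\cup(U\setminus\{s,t\})$, of size $2n-2$, and add a common loop if $N$ is odd. Alice's matroid has the block $\{\sigma(s)\}$ and the blocks $\{u,\sigma(u)\}$ for $u\ne s,t$. Its element $\sigma(t)$ is a loop. Bob's matroid has the block $\{\tau^{-1}(t)\}$ and the blocks $\{\tau^{-1}(u),u\}$ for $u\ne s,t$. Its element $\tau^{-1}(s)$ is a loop. Both have rank $n-1$.

Let $u_0=s,w_1,u_1,\ldots$ be the walk from $s$. If it first reaches $t$ at $u_\ell$, then
$$
\{w_1,\ldots,w_\ell\}\cup(U\setminus\{u_0,\ldots,u_\ell\})
$$
is a common base. Conversely, let $B$ be a common base. Then $w_1\in B$. If $w_i\in B$, then $u_i\ne s$, because $\tau^{-1}(s)$ is a loop. If also $u_i\ne t$, then Bob's block forces $u_i\notin B$, and Alice's block forces $w_{i+1}\in B$. The walk eventually returns to $s$, so it must meet $t$ first.

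Thus a common base exists iff $\SC_n(\sigma,\tau)=1$. The players run the algorithm with public coins, and the owner of the queried matroid announces each answer with one bit. Now apply Theorem~\ref{thsc}.
\end{proof}

The same bound holds for any oracle that returns $O(1)$ bits about one matroid at a time. Using many small instances instead of one large one, we also get a bound for approximation:

\begin{theorem}
There is an $\eps_0>0$ such that the following holds for $1/N\le\eps\le\eps_0$. A randomized algorithm that finds, with probability at least $2/3$, a common independent set of at least $1-\eps$ times the maximum size needs $\Omega(N\log(1/\eps))$ independence queries.
\end{theorem}

\begin{proof}
Let $\delta=10^{-5}$. Repeat the algorithm a constant number of times, check each output with two queries, and keep the largest valid one (or the empty set). This makes the failure probability at most $\delta/4$.

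Put $n=\lfloor\delta/(4\eps)\rfloor$ and $k=\lfloor N/(2n)\rfloor$. If $\eps_0$ is small, then $n$ is large enough for Theorem~\ref{thinfo}. Take the direct sum of $k$ instances from the previous proof, for independent uniform pairs $(\sigma_i,\tau_i)$, and pad it with loops. Guess that $\SC_n(\sigma_i,\tau_i)=1$ iff the output has $n-1$ elements in the $i$th instance. Each wrong guess means a loss of at least one element against the optimum, which is at most $kn$. So a successful run makes at most $\eps kn\le\delta k/4$ wrong guesses.

We can therefore fix the coins so that the expected fraction of wrong guesses is at most $\delta/2$. At least $k/2$ of the guesses then have error at most $\delta$. Let $\Pi$ be the sequence of answers to the queries. Each value of $\Pi$ is a rectangle, so $\sigma_i$ and $\tau_i$ are independent given $\Pi$. Since the $k$ pairs are independent, Theorem~\ref{thinfo} gives
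$$
\Ent(\Pi)\ \ge\ \sum_{i=1}^k\Inf(\sigma_i,\tau_i;\Pi)\ \ge\ \frac k2\cdot10^{-6}\,n\ln n\ \in\ \Omega(N\log(1/\eps)).
$$
The worst-case number of queries is at least $\Ent(\Pi)/\ln2$.
\end{proof}

\subsection{Graph problems}

Here the edges of an $N$-vertex graph are divided between Alice and Bob.

\begin{corollary}
Undirected $s$-$t$ connectivity, directed $s$-$t$ reachability and bipartiteness have randomized communication complexity $\Theta(N\log N)$.
\end{corollary}

\begin{proof}
Give Alice the edges $u\to\sigma(u)$ and Bob the edges $w\to\tau(w)$. Subdivide the edge leaving each vertex $v$ by a new vertex $v'$, so that no edge is held by both players. With or without directions, $t$ can be reached from $s$ iff $\SC_n(\sigma,\tau)=1$. The undirected graph is bipartite with $s$ and $t$ on the same side, so adding the edge $st$ creates an odd cycle iff $\SC_n(\sigma,\tau)=1$. Padding with isolated vertices gives the lower bounds for all $N$.

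The upper bounds are well known. For reachability the players announce newly reached vertices one at a time. For bipartiteness Alice either reports an odd cycle of her own or sends a spanning forest of her edges.
\end{proof}

\begin{corollary}
Deciding whether a bipartite graph on $N$ vertices ($N$ even) has a perfect matching needs $\Omega(N\log N)$ bits of randomized communication, even if all degrees are at most 2.
\end{corollary}

\begin{proof}
For $v\in U\cup W$, create a left vertex $v^+$ if $v\ne t$ and a right vertex $v^-$ if $v\ne s$. Whenever both endpoints exist, give Alice the edges $v^+v^-$ and $u^+\sigma(u)^-$, and give Bob the edges $w^+\tau(w)^-$. Pad with isolated edges.

A path from $s$ to $t$, together with the edges $v^+v^-$ for $v$ off the path, gives a perfect matching. If $t$ is not on the cycle of $s$, then that cycle gives a component with one more left vertex than right vertices, so there is no perfect matching.
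\end{proof}

\subsection{Pointer chasing}

In $k$-step pointer chasing, Alice and Bob each hold a function from $\{1,\ldots,N\}$ to itself. They must output the point reached from 1 by applying their functions in turn, for $k$ steps in all. The obvious protocol uses $O(k\log N)$ bits. Fischer, Oshman, Ros\'en and Roth~\cite{forr} proved a randomized lower bound of $\Omega(k\log(N/k))$ for unlimited rounds, which leaves a gap when $k$ is close to $N$.

\begin{corollary}
For $k\le N$, $k$-step pointer chasing needs $\Omega(k\log k)$ bits of randomized communication.
\end{corollary}

\begin{proof}
Take an instance of $\SC_n$ with $n=\lfloor k/2\rfloor$, and start at $s$. Redirect Alice's pointer at $t$ to a new point $t'$, which Bob maps back to $t$. After $k$ steps the walk is at $t$ or $t'$ iff $\SC_n(\sigma,\tau)=1$.
\end{proof}

This is $\Omega(k\log N)$ for $k\ge\sqrt N$, and the bound of~\cite{forr} covers smaller $k$. So the obvious protocol is optimal up to a constant factor for all $k\le N$.

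\section{Open Problems}

We close with three questions. First, do randomized algorithms for matroid intersection need $N^{1+\Omega(1)}$ independence queries? Our instances cannot show this, since they can be learned completely with $O(N\log N)$ queries. Our argument also gives nothing superlinear for rank queries, whose answers have $\log N$ bits.

Second, what is the communication complexity of bipartite perfect matching? For randomized protocols it now lies between $\Omega(N\log N)$ and the $O(N\log^2N)$ of~\cite{bbemn}.

Third, is the \emph{quantum} communication complexity of $\SC_n$ superlinear? By Proposition~\ref{proprank}, the rank bounds of~\cite{bw} cannot show this, even for exact protocols. Our proof conditions on a transcript and uses the fact that $M$ has nonnegative entries, and we know no quantum substitute for either step.

\appendix

\section{Proof of Proposition~\ref{proprank}}\label{apprank}

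\begin{proof}
Fix linear orders on $U$ and $W$, so that every bijection between their subsets has a sign. Consider a coloring $c:U\cup W\to\{1,2,3\}$ with $c(s)=1$ and $c(t)=2$. Let $S\subseteq U$ and $T\subseteq W$ be the vertices of color 3. Put $a_c(\sigma)=(-1)^{|S|}\,{\rm sgn}(\sigma|_S)$ if $\sigma$ preserves colors, and $a_c(\sigma)=0$ otherwise. Put $b_c(\tau)={\rm sgn}(\tau|_T)$ if $\tau$ preserves colors, and $b_c(\tau)=0$ otherwise.

The product $a_c(\sigma)b_c(\tau)$ vanishes unless $c$ is constant on every cycle. In that case it equals $(-1)^{|S|}{\rm sgn}(\pi|_S)$, which is $-1$ to the number of cycles of color 3. If $s$ and $t$ share a cycle, there is no such coloring. Otherwise each of the remaining cycles contributes a factor $1+1-1=1$ to the sum over $c$. Hence
$$
1-\SC_n(\sigma,\tau)=\sum_c a_c(\sigma)\,b_c(\tau),
$$
and the sum has at most $9^n$ terms.

For the covers, let $S\subseteq U$ contain $s$ but not $t$, and let $T\subseteq W$. The rectangles ``$\sigma(S)=T$ and $\tau(T)=S$'' cover exactly the zeroes. The rectangles ``$\sigma(S)=T$ and $\tau(T)=(S\setminus\{s\})\cup\{t\}$'' cover exactly the ones.
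\end{proof}

\section{Proof of Lemma~\ref{lemtrace}}\label{apptrace}

\begin{proof}
Let $\rho=1-\theta$ and $G=(I-\rho M)^{-1}$, so that $\|G\|\le1/\theta$. We have to bound the trace of
$$
A=\sum_{\ell\ge2}\rho^\ell M^\ell=G-I-\rho M.
$$
We first note two facts about $G$. For any real vector $v$, putting $g=Gv$ gives
\begin{equation}\label{eqpos}
\langle v,Gv\rangle=\langle g-\rho Mg,\,g\rangle\ge0.
\end{equation}
Also $f_i=\theta Gf_i+\rho G(I-M)f_i$, and therefore
\begin{equation}\label{eqslow}
\langle f_i,Gf_i\rangle\ge\frac1\theta-\frac{\eps}{\theta^2}.
\end{equation}

Split the singular value decomposition of $M$ as $M=M_1+M_2$, where $M_1$ takes the singular values above $1/2$. Since $\|M\|_F^2\le K$, we have ${\rm rank}(M_1)\le4K$, $\|M_2\|\le1/2$ and $\|M_2\|_F^2\le K$. Let $G_2=(I-\rho M_2)^{-1}$, so $\|G_2\|\le2$. From
$$
G=G_2+\rho\,GM_1G_2\qquad\mbox{and}\qquad G_2=I+\rho M_2+\rho^2M_2G_2M_2
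$$
we get $A=A_1+A_2$, where $A_1=\rho(GM_1G_2-M_1)$ has rank at most $8K$ and $A_2=\rho^2M_2G_2M_2$.

Let $S$ be the span of $f_1,\ldots,f_k$ and the range of $A_1$. Its dimension is at most $8K+2\le10K$. Let $C$ be the orthogonal projector onto $S^\perp$. Then $CA_1=0$, so
$$
|\tr(CA)|=|\tr(CA_2)|\le\|CM_2\|_F\,\|G_2M_2\|_F\le2K.
$$
Extend $f_1,\ldots,f_k$ to an orthonormal basis of $S$. Each basis vector $v$ has $\langle v,Av\rangle\ge\langle v,Gv\rangle-2$. We use~(\ref{eqslow}) for the $f_i$ and~(\ref{eqpos}) for the others, and obtain
$$
\tr(A)=\tr((I-C)A)+\tr(CA)\ \ge\ k\Big(\frac1\theta-\frac{\eps}{\theta^2}\Big)-20K-2K.
$$
\end{proof}

\end{document}
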